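# Subdifferential graphs are rectifiable: semi-algebraic functions, convex functions, and their compositions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drusvyatskiy and Lewis proved that the Clarke subdifferential of a proper semi-algebraic function on $\mathbb R^n$ has an $n$-dimensional graph. They noted that their theorem covers neither smooth nor convex functions. We prove that the graph is countably $\mathcal H^n$-rectifiable, and of dimension exactly $n$, for every proper function built from semi-algebraic, convex and $C^{1,1}$ functions by sums and compositions satisfying the usual qualification conditions. The main step is rectifiability for differences of convex functions. That step also answers, in the measure-theoretic sense of rectifiability, a problem of Pokorný and Rataj on normal bundles and the problem of the directions of segments on a convex surface.

## 1. Introduction

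For $f:\mathbb R^n\to[-\infty,+\infty]$, let $\hat\partial f\subset\partial f\subset\partial_cf$ be the regular, limiting and Clarke subdifferentials, and let $\partial^\infty f$ be the horizon subdifferential [RW]. As in [DL],
$$\partial_cf(x)=\{v:(v,-1)\in\operatorname{cl}\operatorname{conv}N_{\operatorname{epi}f}(x,f(x))\},$$
and all subdifferentials are empty where $f$ is infinite.

A function is *DC* if it is a difference of two finite convex functions. Every locally $C^{1,1}$ function is DC [Ha].

A set is *$n$-rectifiable* if, up to an $\mathcal H^n$-null set, it lies in countably many Lipschitz images of $\mathbb R^n$. One may equivalently use $n$-dimensional $C^1$ submanifolds [Fe, 3.2.29].

### Previous results

* **Semi-algebraic functions.** For proper semi-algebraic (or o-minimally definable) $f$, the graphs of $\hat\partial f$, $\partial f$ and $\partial_cf$ have dimension $n$ [DL, Theorem 3.7]. Drusvyatskiy, Ioffe and Lewis [DIL] proved that if $f$ is also lower semicontinuous (lsc), then $\operatorname{gph}\partial f$ has local dimension $n$ at every point. They showed that this local statement fails for $\partial_cf$.
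* **Convex functions.** The graph is a Lipschitz $n$-manifold (Minty [Mi]). Poliquin and Rockafellar [PoR] proved a local version for prox-regular functions.
* **DC functions.** Fu, Pokorný and Rataj [FPR] proved that $\operatorname{gph}\partial_cf$ has locally finite $n$-dimensional upper Minkowski content. They built on the theorem of Ewald, Larman and Rogers [ELR] that the directions of segments on the boundary of a convex body in $\mathbb R^d$ form a set of $\sigma$-finite $\mathcal H^{d-2}$ measure.

The last two statements bound size and do not imply rectifiability. Pokorný and Rataj [PR, Problem 10.1] asked whether the unit normal bundle associated with a DC function is rectifiable. They noted that a positive answer would settle the long-standing problem of rectifiability of the set of directions of segments. That set is known to be rectifiable for $d=3$ [PZ]. To my knowledge, both problems have remained open in general.

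### New results

Let $\mathcal T$ be the smallest class of extended-real-valued functions on Euclidean spaces with the following properties.

* **(T1)** It contains every semi-algebraic function, and more generally every function definable in some o-minimal structure on the real field. It contains every proper lsc convex function and every DC function.
* **(T2)** Let $g\in\mathcal T$ be proper and lsc, and let $F:\mathbb R^n\to\mathbb R^m$ be locally Lipschitz with components in $\mathcal T$. Suppose that, wherever $g(F(x))$ is finite, the only $y\in\partial^\infty g(F(x))$ with $0\in\partial\langle y,F\rangle(x)$ is $y=0$. Then $g\circ F\in\mathcal T$.
* **(T3)** Let $f_1,f_2\in\mathcal T$ be proper and lsc, with $\partial^\infty f_1(x)\cap-\partial^\infty f_2(x)=\{0\}$ wherever both are finite. Then $f_1+f_2\in\mathcal T$.

These are the standard qualification conditions. They hold automatically when $g$, respectively $f_1$, is locally Lipschitz.

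**Theorem A.** *Let $f\in\mathcal T$ be a function on $\mathbb R^n$.*

1. *The graph of $\partial_cf$ is $n$-rectifiable.*
2. *If $f$ is proper, the graphs of $\hat\partial f$, $\partial f$ and $\partial_cf$ have positive $\mathcal H^n$ measure, and so have Hausdorff dimension exactly $n$. If $f$ is also lsc, the same holds for every nonempty relatively open subset of $\operatorname{gph}\partial f$.*
3. *The set $\{(x,v):v\in\partial_cf(x)\setminus\operatorname{ri}\partial_cf(x)\}$ is $\mathcal H^n$-null.*
4. *Let $g\in\mathcal T$ be a function on $\mathbb R^m$, and let $F:\mathbb R^n\to\mathbb R^m$ have components in $\mathcal T$. With no qualification condition, the following mapping has an $n$-rectifiable graph:*
$$x\mapsto\Big\{\sum_i y_iv_i:\ y\in\partial_cg(F(x)),\ v_i\in\partial_cF_i(x)\Big\}.$$

For semi-algebraic sets, Hausdorff dimension equals semi-algebraic dimension. So Theorem A contains Theorems 3.5, 3.7 and 5.3 of [DL], and the local dimension theorem of [DIL] for $\operatorname{gph}\partial f$.

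The core of the proof is the following theorem.

**Theorem B.** *Let $a,b:\mathbb R^n\to\mathbb R$ be convex, and put*
$$\Gamma(a,b)=\{(x,v):v\in\partial a(x)-\partial b(x)\},\qquad k(x)=\dim(\partial a(x)-\partial b(x)).$$

1. *$\Gamma(a,b)$ is $n$-rectifiable.*
2. *If $Y\subset\Gamma(a,b)$ is universally measurable and its fibre over each $x$ is $\mathcal H^{k(x)}$-null, then $\mathcal H^n(Y)=0$.*

**Corollary C.** *For $f\in\mathcal T$ there are countably many $C^1$ maps $\xi_j$, defined on open subsets of $\mathbb R^n$, with the following property. For almost every $v$, every Clarke critical point $x$ of $f-\langle v,\cdot\rangle$ equals some $\xi_j(v)$ and is nondegenerate, meaning $v\in\operatorname{ri}\partial_cf(x)$.*

**Corollary D.**

1. *If $f\ge0$ is DC on $\mathbb R^d$, then $\{(x,v/|v|):f(x)=0,\ 0\ne v\in\partial_cf(x)\}$ is $(d-1)$-rectifiable.*
2. *Let $K\subset\mathbb R^d$, $d\ge3$, be a convex body. Consider the pairs $(\sigma,u)$ of unit vectors such that the face of $K$ with outer normal $u$ contains a nondegenerate segment of direction $\sigma$. These pairs form a $(d-2)$-rectifiable set. In particular, so do the directions of segments in $\partial K$.*

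The set in D(1) contains the unit normal bundle of [PR]. All our rectifiability statements allow an exceptional null set, and we do not claim that it can be removed.

Two restrictions in the definition of $\mathcal T$ are necessary.

* $C^{1,1}$ cannot be replaced by $C^{1,\alpha}$ with $\alpha<1$, since an $\alpha$-Hölder function on $\mathbb R$ can have a graph of dimension $2-\alpha$ [BU].
* The qualification in (T2) cannot be dropped. Let $g$ be the indicator of $\{0\}$, and let $F$ be smooth with zero set a Cantor set $Z\subset\mathbb R$ of positive length. Then $\operatorname{gph}\partial_c(g\circ F)=Z\times\mathbb R$.

### Method

The gradient graphs of mollifications of $a-b$ converge to a rectifiable current. The difficulty is that cancellation in the limit could make this current miss much of $\Gamma(a,b)$. We cover the missed part by cells adapted to $a+b$. In each cell we differentiate a degree identity in the direction of the convex function $a+b+\frac12|x|^2$. This shows that an open family of projections sends most of the missed part into thin sets. An averaging argument shows that this is impossible for a set of positive $\mathcal H^n$ measure.

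## 2. Conventions and standard tools

Write $|A|$ for Lebesgue measure, $B_r$ for the closed Euclidean ball of radius $r$ about $0$, and $X^r=X+B_r$. The letter $C$ denotes constants depending only on $n$. We use the following facts.

**Monge–Ampère measure** [Gu, Chapter 1]. For finite convex $c$, the formula $\mu_c(A)=|\partial c(A)|$ defines a Radon measure. It equals $\det D^2c\,dx$ when $c$ is smooth. If $c_j\to c$ locally uniformly, then $\mu_{c_j}\to\mu_c$ vaguely.

**Federer–Fleming compactness** [Si, Theorem 27.3]. A sequence of integer-multiplicity rectifiable currents without boundary and with locally uniformly bounded mass has a subsequence converging to such a current.

**Densities** [Ma, Theorem 6.2]. If a Borel set $\Gamma$ has locally finite $\mathcal H^n$ measure, then $\limsup_{s\to0}s^{-n}\mathcal H^n(\Gamma\cap(z+B_s))<\infty$ for $\mathcal H^n$-almost every $z\in\Gamma$.

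**Convex bodies** [Sc]. If $K$ has centroid $g$, then $K-K\subset(n+1)(K-g)$. If $K=-K$, there is an ellipsoid $\mathcal E$ with $\mathcal E\subset K\subset\sqrt n\,\mathcal E$ (John).

**Truncation.** Let $h$ be proper and convex, and let $v\in\partial h(x)$ with $|v|\le N$. Then $h^N=\inf_z\{h(z)+N|\cdot-z|\}$ is finite, convex and $N$-Lipschitz, with $h^N(x)=h(x)$ and $v\in\partial h^N(x)$. Indeed, $h^N$ lies between $h$ and the supporting affine function of slope $v$. In particular, a convex function on an open ball agrees on any smaller ball with a finite convex function on $\mathbb R^n$.

In Sections 3 and 4 we fix finite convex functions $a,b$ and put
$$f=a-b,\quad c=a+b+\tfrac12|\cdot|^2,\quad\mu=\mu_c,\quad\Gamma=\Gamma(a,b),\quad\Gamma|A=\Gamma\cap(A\times\mathbb R^n).$$
The set $\Gamma|X$ is compact whenever $X$ is compact.

## 3. Cells

This section is a functional version of the cap coverings of [ELR] and [BL]. Lemma 3.3 is a localized form of the estimate in [FPR]. We include proofs because we need the geometry of the cells.

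Fix $r>0$. For $x\in\mathbb R^n$ define
$$G_x(y)=c(x)+c^*(y)-x\cdot y,\qquad K_x(\lambda)=\{G_x\le\lambda r^2\},\qquad K_x=K_x(1),$$
$$E_x=K_x-K_x,\qquad\|z\|_x=12r^{-2}\max_{w\in E_x}z\cdot w.$$
Let $P_x$ be the closed unit ball of $\|\cdot\|_x$, and put $S_x(\rho)=x+\rho P_x$.

The function $G_x$ is convex and nonnegative, and it vanishes exactly on $\partial c(x)$. So for $y_0\in\partial c(x)$ and $0<\lambda\le\lambda'$,
$$K_x(\lambda')-y_0\subset(\lambda'/\lambda)(K_x(\lambda)-y_0).\tag{3.1}$$
Strong convexity of $c$ gives $G_x(y)\le\frac12|y-y_0|^2$. It also gives $G_x(y)\ge\frac12|x-x'|^2$ whenever $y\in\partial c(x')$. Since $\partial c$ is surjective,
$$B_r\subset E_x,\qquad P_x\subset B_{r/12},\qquad K_x\subset\partial c(x+B_{2r}).\tag{3.2}$$

**Lemma 3.1.** *If $x'\in S_x(3)$ and $y_0\in\partial c(x)$, then*
$$\tfrac12E_x\subset E_{x'}\subset2E_x,\qquad\partial c(x')\subset K_x,\qquad\kappa:=c(x')-c(x)-y_0\cdot(x'-x)\le r^2/4.$$

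*Proof.* Put $\ell(y)=(x'-x)\cdot(y-y_0)$, so that $G_{x'}=G_x-\ell+\kappa$. By (3.1), $y-y_0\in\max(1,G_x(y)/r^2)E_x$. Therefore $|\ell|\le\frac14\max(r^2,G_x)$.

It follows that $G_x-\ell\ge-r^2/4$. As $\min G_{x'}=0$, we get $0\le\kappa\le r^2/4$.

Where $G_x\le r^2/2$ we now have $G_{x'}\le r^2$. Where $G_x>r^2$ we have $G_{x'}\ge\frac34G_x$. Hence $K_x(\frac12)\subset K_{x'}\subset K_x(2)$ and $\partial c(x')\subset K_x$. The comparison of $E_x$ with $E_{x'}$ follows from (3.1). ∎

**Lemma 3.2.** *Every nonempty compact set $X$ contains finitely many points $x_i$ with the following properties, where the subscript $i$ abbreviates $x_i$.*

1. *The sets $S_i(1)$ cover $X$.*
2. *The sets $S_i(3)$ lie in $X^r$, and no point belongs to more than $C$ of them.*
3. *$\sum_i|E_i|\le C\mu(X^{2r})$.*

*Proof.* By (3.2), the sets $E_x$ with $x\in X$ are uniformly bounded, so the corresponding $P_x$ contain a common ball. We can therefore choose a finite maximal family in $X$ for which the sets $S_i(1/5)$ are disjoint.

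For $x\in X$, the set $S_x(1/5)$ meets some $S_i(1/5)$. Lemma 3.1, used twice, gives $\|\cdot\|_i\le4\|\cdot\|_x$. So $\|x-x_i\|_i\le1$, which proves (1).

Disjointness and comparison of volumes give a packing bound. Suppose the norms $\|\cdot\|_j$, $j\in J$, are within a factor $M$ of one norm, and the $x_j$ lie in a ball of radius $M$ for that norm. Then $\#J\le(1+5M^2)^n$. Together with Lemma 3.1 and (3.2), this proves (2).

For (3), let $g_i$ be the centroid of $K_i$, let $\gamma=1/(2n+2)$, and put $K_i^-=g_i+\gamma E_i$. Suppose $y\in K_i^-\cap K_j^-$ and $w\in\gamma E_i$. Then $y\pm w\in K_i$ and $y\in K_j$. The function $G_i-G_j$ is affine with gradient $x_j-x_i$. Hence
$$G_j(y+w)+G_j(y-w)=2G_j(y)+G_i(y+w)+G_i(y-w)-2G_i(y)\le4r^2,$$
$$(x_j-x_i)\cdot w\le G_i(y+w)+G_j(y)\le2r^2.$$
The first line and (3.1) give $E_i\subset(2/\gamma)E_j$, and the same holds with $i,j$ exchanged. The second line gives $\|x_j-x_i\|_i\le24/\gamma$.

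By the packing bound, the sets $K_i^-$ have overlap at most $C$. They lie in $\partial c(X^{2r})$ by (3.2), and $|K_i^-|=\gamma^n|E_i|$. This proves (3). ∎

For each $i$ choose $p_i\in\partial a(x_i)$ and $q_i\in\partial b(x_i)$, and put $y_i=p_i+q_i+x_i\in\partial c(x_i)$. Define
$$\alpha_i(x)=a(x)-a(x_i)-p_i\cdot(x-x_i).$$
This function lies between $0$ and $c(x)-c(x_i)-y_i\cdot(x-x_i)$. By Lemma 3.1, it is at most $r^2/4$ on $S_i(3)$.

For $x\in S_i(2)$, $p\in\partial a(x)$ and $z\in P_i$, we get $(p-p_i)\cdot z\le\alpha_i(x+z)\le r^2/4$. The same argument applies to $b$. By the definition of $\|\cdot\|_i$, this means
$$\partial a(S_i(2))\subset p_i+3E_i,\qquad\partial b(S_i(2))\subset q_i+3E_i.\tag{3.3}$$

**Lemma 3.3.** *For compact $X$ and $r>0$, the set $\Gamma|X$ is covered by at most $Cr^{-n}\mu(X^{2r})$ balls of radius $r$. Consequently, for every $\mu$-measurable set $A$,*
$$\mathcal H^n(\Gamma|A)\le C\mu(A).\tag{3.4}$$

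*Proof.* By (3.2) and (3.3), the sets $(x_i+B_{r/12})\times(p_i-q_i+6E_i)$ cover $\Gamma|X$. Since $B_r\subset E_i$, the set $6E_i$ is covered by $C|E_i|r^{-n}$ balls of radius $r/2$. Lemma 3.2(3) gives the first claim.

Letting $r\to0$ proves (3.4) for compact sets. Increasing unions give it for open sets, and outer regularity of $\mu$ gives it in general. ∎

For a symmetric matrix $Q$, define $\pi_Q(x,v)=v+Qx$, and let $\|Q\|$ be the operator norm.

**Lemma 3.4.** *Let $0<\delta<1/2$. For each $i$ there is an open convex set $\Omega_i$ with $S_i(1)\subset\Omega_i\subset S_i(2)$ and the following property. For every symmetric $Q$ with $\|Q\|\le1$, the set*
$$W_{i,Q}=\pi_Q(\Gamma|\partial\Omega_i)+\delta E_i$$
*is covered by at most $C\delta^{1-n}$ translates of $3\delta E_i$.*

*Proof.* Choose a linear isomorphism $L$ with $B_1\subset L^{-1}P_i\subset B_{\sqrt n}$. The body $r^{-2}L^{\mathsf T}E_i$ has support function $\|Lu\|_i/12$. So it lies between $B_{1/(12\sqrt n)}$ and $B_{1/12}$.

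By (3.3), the convex function $u\mapsto r^{-2}\alpha_i(x_i+Lu)$ has subgradients of norm at most $1$ on $\hat X=2L^{-1}P_i$. Let $\hat a$ be its truncation at level $1$, and define $\hat b$ from $b$ in the same way. The affine map
$$(x,v)\mapsto\big(L^{-1}(x-x_i),\ r^{-2}L^{\mathsf T}(v-p_i+q_i)\big)$$
sends $\Gamma|S_i(2)$ into $\Gamma(\hat a,\hat b)|\hat X$.

Apply Lemma 3.3 to $\hat a,\hat b,\hat X$ with radius $\delta/(12\sqrt n)$. The relevant Monge–Ampère mass is at most $C$, because $\hat a,\hat b$ are $1$-Lipschitz and $\hat X\subset B_{2\sqrt n}$. Pulling back, we cover $\Gamma|S_i(2)$ by $C\delta^{-n}$ translates of the box $\delta P_i\times\delta E_i$.

Each box meets $\{\|x-x_i\|_i=\rho\}\times\mathbb R^n$ only for $\rho$ in an interval of length $2\delta$. So for some $\rho\in(1,2)$, at most $C\delta^{1-n}$ boxes meet this set. Put $\Omega_i=\{\|x-x_i\|_i<\rho\}$. Since $QP_i\subset B_r\subset E_i$, the map $\pi_Q$ sends each box into a translate of $2\delta E_i$. ∎

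## 4. The graph over points of differentiability

Let $\mathcal D$ be the Borel set where both $a$ and $b$ are differentiable. Their gradients are continuous relative to $\mathcal D$, and $\Gamma|\mathcal D$ is the graph of $\nabla f$ over $\mathcal D$.

**Proposition 4.1.** *$\Gamma|\mathcal D$ is $n$-rectifiable.*

The proof occupies the rest of this section.

### Step 1. Limits of Hessian determinants

Let $a_\varepsilon,b_\varepsilon$ be standard radial mollifications. Put $f_\varepsilon=a_\varepsilon-b_\varepsilon$ and $c_\varepsilon=a_\varepsilon+b_\varepsilon+\frac12|\cdot|^2$. The gradients are locally uniformly bounded. Passing to the limit in the subgradient inequalities shows:
$$\text{if }x_\varepsilon\to x,\text{ then every cluster point of }(x_\varepsilon,\nabla f_\varepsilon(x_\varepsilon))\text{ lies in }\Gamma.\tag{4.1}$$

For symmetric $Q$, expand
$$\det\big(D^2f_\varepsilon(x)+Q+tD^2c_\varepsilon(x)\big)=\sum_{l=0}^nt^l\,m_l^\varepsilon(Q,x).$$
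If $\|Q\|\le1$, then $-D^2c_\varepsilon\le D^2f_\varepsilon+Q\le D^2c_\varepsilon$. Simultaneous diagonalization gives
$$|m_l^\varepsilon(Q,\cdot)|\le\tbinom nl\det D^2c_\varepsilon.\tag{4.2}$$

Each $m_l^\varepsilon$ is a polynomial in $Q$ of degree at most $n$. By (4.2), its coefficients are bounded by $C\det D^2c_\varepsilon$. Also $\det D^2c_\varepsilon\,dx\to\mu$. So along a sequence $\varepsilon\to0$,
$$m_l^\varepsilon(Q,\cdot)\,dx\to m_l(Q,\cdot)\,\mu\quad\text{vaguely, for all }l\text{ and }Q.$$
Here $m_l(Q,x)$ is a polynomial in $Q$ whose coefficients are Borel functions of $x$ bounded by $C$. Since $m_n^\varepsilon=\det D^2c_\varepsilon$, we may take $m_n\equiv1$.

### Step 2. The rectifiable part

The area element of the graph of $\nabla f_\varepsilon$ is $|\det(D^2f_\varepsilon+\sqrt{-1}\,I)|$. By the coefficient bound, this is at most $C\det D^2c_\varepsilon$.

By Federer–Fleming compactness, a subsequence of these oriented graphs converges to a rectifiable current $T$. This is Fu's differential cycle [Fu], whose existence for DC functions is due to [PR]. By (4.1), the mass measure $\|T\|$ is carried by a Borel $n$-rectifiable set $R\subset\Gamma$.

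Let $\omega_Q$ be the pullback by $\pi_Q$ of the volume form of $\mathbb R^n$. For $\psi\in C_c^\infty(\mathbb R^n)$, integrate $\psi(x)\omega_Q$ over the graphs and pass to the limit:
$$\int\psi\,m_0(Q,\cdot)\,d\mu=\int\psi(x)\,\langle\vec T,\omega_Q\rangle\,d\|T\|(x,v).$$

Put $A=\{x\in\mathcal D:(x,\nabla f(x))\notin R\}$. Then $\|T\|(A\times\mathbb R^n)=0$. Hence $m_0(Q,\cdot)=0$ $\mu$-almost everywhere on $A$, for each $Q$. Using rational $Q$, we find that the polynomial $m_0(\cdot,x)$ is zero for $\mu$-almost every $x\in A$.

It remains to prove that $\mathcal H^n(\Gamma|A)=0$. Suppose this fails.

### Step 3. A uniform compact piece

For $\mu$-almost every $x\in A$, the least $j$ with $m_j(\cdot,x)\not\equiv0$ belongs to $\{1,\dots,n\}$. The polynomial $m_j(\cdot,x)$ is bounded away from zero on some rational ball in $\{\|Q\|\le1\}$. By (3.4), discarding a $\mu$-null subset of $A$ removes an $\mathcal H^n$-null subset of $\Gamma|A$.

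Now use countable decomposition, the density theorem and inner regularity. We obtain a compact set $X\subset A$, an index $j\ge1$, a ball $\mathcal Q\subset\{\|Q\|\le1\}$ of symmetric matrices, a number $\theta>0$ and a fixed sign such that
$$m_l(Q,x)=0\quad(l<j),\qquad\pm m_j(Q,x)\ge\theta\qquad(x\in X,\ Q\in\mathcal Q).\tag{4.3}$$
Moreover, the restriction $\nu$ of $\mathcal H^n$ to $\Gamma|X$ has total mass $0<\|\nu\|<\infty$ and satisfies
$$\nu(z+B_s)\le C's^n\qquad(z\in\mathbb R^{2n},\ s>0).\tag{4.4}$$
Constants $C'$ may depend on these choices, but not on $r$, $\delta$, $i$ or $\varepsilon$.

Fix $r>0$ and $0<\delta<1/2$. Take the cells of Lemmas 3.2 and 3.4 for $X$. Let $\nu_i$ be the restriction of $\nu$ to $\Omega_i\times\mathbb R^n$.

### Step 4. The differentiated degree identity

**Claim.** For every $i$ and every $Q\in\mathcal Q$,
$$\nu_i\{z:\pi_Qz\notin W_{i,Q}\}\le C'\delta^{-n}\mu(S_i(3)\setminus X).\tag{4.5}$$

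Put $Z=\pi_Q(\Gamma|\partial\Omega_i)$, and let $\mathcal E$ be the John ellipsoid of $E_i$. Take a fixed mollifier and transform it linearly so that it is supported in $\frac\delta4\mathcal E$. Convolve it with the characteristic function of the complement of $Z+\frac\delta2E_i$.

The result is a smooth function $\phi$ with values in $[0,1]$. It vanishes near $Z$, equals $1$ outside $W_{i,Q}$, and satisfies
$$|D^k\phi(v)[w,\dots,w]|\le C\delta^{-k}\qquad(w\in E_i,\ k\le n).\tag{4.6}$$

Define
$$u_t(x)=\nabla f_\varepsilon(x)+Qx+t(\nabla c_\varepsilon(x)-y_i).$$
The Piola identity gives
$$\partial_t\big[\phi(u_t)\det Du_t\big]=\operatorname{div}\big[\phi(u_t)\,(\operatorname{adj}Du_t)\,\partial_tu_t\big].$$
By (4.1), for small $\varepsilon$ and then small $|t|$, the function $\phi(u_t)$ vanishes near $\partial\Omega_i$. So $\int_{\Omega_i}\phi(u_t)\det Du_t\,dx$ is constant near $t=0$. Since $j\ge1$, its $j$-th Taylor coefficient vanishes:
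$$\sum_{l=0}^j\int\psi_l^\varepsilon\,m_l^\varepsilon(Q,\cdot)\,dx=0,\tag{4.7}$$
where
$$\psi_l^\varepsilon(x)=\frac{\mathbf 1_{\Omega_i}(x)}{(j-l)!}\,D^{j-l}\phi\big(\nabla f_\varepsilon(x)+Qx\big)\big[\nabla c_\varepsilon(x)-y_i,\dots,\nabla c_\varepsilon(x)-y_i\big].$$

For small $\varepsilon$ and $x\in\Omega_i$, the vector $\nabla c_\varepsilon(x)$ is an average of elements of $\partial c(S_i(3))\subset K_i$. Hence $\nabla c_\varepsilon(x)-y_i\in E_i$, and (4.6) gives $|\psi_l^\varepsilon|\le C\delta^{-n}$.

We now pass to the limit in (4.7). Define $\psi_l$ on $X$ by the same formula, with $\nabla f,\nabla c$ in place of $\nabla f_\varepsilon,\nabla c_\varepsilon$. Then $\psi_l$ is continuous on $X$, and
$$\psi_l^\varepsilon(x_\varepsilon)\to\psi_l(x)\quad\text{whenever }x_\varepsilon\to x\in X.$$
Away from $\partial\Omega_i$, both facts follow from $X\subset\mathcal D$. On $\partial\Omega_i$, they hold because $\phi$ vanishes near $Z$. By Tietze's theorem and a cutoff, extend $\psi_l$ to a continuous function supported in $S_i(3)$ and bounded by $C\delta^{-n}$.

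Let $\eta>0$. By compactness there is an open set $U\supset X$ on which $|\psi_l^\varepsilon-\psi_l|\le\eta$ for all small $\varepsilon$. The sets $S_i(3)$ and $S_i(3)\setminus U$ are compact. So (4.2) and vague convergence give
$$\limsup_{\varepsilon\to0}\int|\psi_l^\varepsilon-\psi_l|\,|m_l^\varepsilon|\,dx\le C\eta\,\mu(S_i(3))+C\delta^{-n}\mu(S_i(3)\setminus X).$$
Also $\int\psi_lm_l^\varepsilon\,dx\to\int\psi_lm_l\,d\mu$. The part of this last integral outside $X$ is at most $C\delta^{-n}\mu(S_i(3)\setminus X)$ in absolute value. Letting $\eta\to0$, we deduce from (4.7) that
$$\Big|\sum_{l=0}^j\int_X\psi_l\,m_l(Q,\cdot)\,d\mu\Big|\le C\delta^{-n}\mu(S_i(3)\setminus X).$$

By (4.3), only the term $l=j$ survives, and its integrand has one sign. Thus
$$\theta\,\mu\{x\in X\cap\Omega_i:\nabla f(x)+Qx\notin W_{i,Q}\}\le C\delta^{-n}\mu(S_i(3)\setminus X).$$
Together with (3.4), this proves (4.5).

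### Step 5. Choosing a projection

**Claim.** For every $i$ there is $Q_i\in\mathcal Q$ with
$$\nu_i\{z:\pi_{Q_i}z\in W_{i,Q_i}\}\le C'\big(\delta\log(1/\delta)\,|E_i|\,\|\nu_i\|\big)^{1/2}.\tag{4.8}$$

We use Kaufman's averaging method [Ka]. Let $\mathbb P$ be the uniform probability measure on $\mathcal Q$. First we show that
$$\mathbb P\{|\pi_Qz|\le s\}\le C'\min\{1,(s/|z|)^n\}.\tag{4.9}$$
We may assume that $z=(x,v)$ has $|z|\ge4s$ and that the event is nonempty. Then $|v|\le|x|+s$, so $|x|\ge|z|/4$. For a unit vector $e$, the random vector $Qe$ has density at most $C'$, uniformly in $e$. Indeed, after an orthogonal conjugation it is the first column of $Q$, which consists of $n$ of the coordinates on the space of symmetric matrices. This proves (4.9).

Put
$$I_i(Q)=(\nu_i\otimes\nu_i)\{(z,z'):\pi_Q(z-z')\in6\delta E_i\}.$$
Since $B_r\subset E_i$, we can cover $6\delta E_i$ by $C|E_i|r^{-n}$ balls $w+B_{\delta r}$. Fix one centre $w$ and a point $z'\in\Omega_i\times\mathbb R^n$, and set $z_w=z'+(0,w)$.

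The condition $\pi_Q(z-z')\in w+B_{\delta r}$ reads $|\pi_Q(z-z_w)|\le\delta r$. For $z\in\Omega_i\times\mathbb R^n$, it forces $|z-z_w|\le3r$, because $\operatorname{diam}\Omega_i\le r$. By (4.9), (4.4) and summation over dyadic shells,
$$\int\mathbb P\{|\pi_Q(z-z_w)|\le\delta r\}\,d\nu_i(z)\le C'\int_{z_w+B_{3r}}\min\Big\{1,\frac{(\delta r)^n}{|z-z_w|^n}\Big\}\,d\nu(z)\le C'(\delta r)^n\log(1/\delta).$$
Sum over $w$ and integrate over $z'$. By Fubini's theorem, some $Q_i\in\mathcal Q$ satisfies
$$I_i(Q_i)\le C'\delta^n\log(1/\delta)\,|E_i|\,\|\nu_i\|.$$

By Lemma 3.4, $W_{i,Q_i}$ splits into at most $C\delta^{1-n}$ disjoint Borel pieces, each contained in a translate of $3\delta E_i$. By Cauchy–Schwarz, the square of the left side of (4.8) is at most $C\delta^{1-n}I_i(Q_i)$. This proves (4.8).

### Step 6. Conclusion

Lemma 3.2 gives $\|\nu\|\le\sum_i\|\nu_i\|\le C\|\nu\|$. Add (4.5), with $Q=Q_i$, to (4.8), and sum over $i$. Cauchy–Schwarz and Lemma 3.2 yield
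$$\|\nu\|\le C'\delta^{-n}\mu(X^r\setminus X)+C'\big(\delta\log(1/\delta)\,\mu(X^{2r})\,\|\nu\|\big)^{1/2}.$$
Since $X$ is compact, $\mu(X^r\setminus X)\to0$ as $r\to0$. Let $r\to0$ first and then $\delta\to0$. We get $\|\nu\|=0$, a contradiction. This proves Proposition 4.1. ∎

## 5. Proof of Theorem B

We reduce the nonsmooth points to Proposition 4.1 by exchanging some coordinates with their duals. The use of partial conjugates to describe singular sets goes back to Zajíček [Za].

Add $a+b+\frac12|\cdot|^2$ to both $a$ and $b$. This enlarges $\Gamma(a,b)$ and leaves $k(x)$ unchanged. We may therefore assume that $a,b$ are strongly convex, and that the affine hulls of $\partial a(x)$ and $\partial b(x)$ are translates of one subspace $V(x)$, of dimension $k(x)$. Proposition 4.1 handles the points with $k(x)=0$.

**Countably many auxiliary functions.** Fix the following data:

* an integer $k\in\{1,\dots,n\}$ and a splitting of the coordinates as $x=(x',x'')\in\mathbb R^{n-k}\times\mathbb R^k$;
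* vectors $\alpha,\beta\in\mathbb Q^k$;
* a rational $s>0$ and a positive integer $N$.

For $w\in\mathbb R^k$, define the finite convex function
$$a_w(x')=\min_{x''}\{a(x',x'')-w\cdot x''\},$$
and define $b_w$ likewise. Put
$$\varphi_l=\frac{a_\alpha-a_{\alpha+se_l}}s\quad(1\le l\le k),\qquad h=a_\alpha+b_\beta+\sum_la_{\alpha+se_l},$$
$$\tilde f(x',w)=a_\alpha(x')-b_\beta(x')-(w-\alpha+\beta)\cdot\varphi(x').$$

For large $\Lambda$, the two functions
$$\tilde a,\ \tilde b=\Lambda\big(h(x')+|x'|^2+|w|^2\big)\pm\tfrac12\tilde f$$
are convex on $B_{N+1}$. To see this, mollify the convex summands of $h$. The $x'x'$ block of $D^2\tilde f$ then lies between $\pm\Lambda_0D^2h$, the mixed block is bounded, and the $ww$ block is zero. These bounds are uniform in the mollification.

Extend $\tilde a,\tilde b$ from $B_N$ to finite convex functions on $\mathbb R^n$. Let $\tilde{\mathcal D}$ be the set of interior points of $B_N$ where both are differentiable. On $\tilde{\mathcal D}$ define the Borel map
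$$\Theta(x',w)=\Big(\big(x',\varphi(x')\big),\ \big(\nabla_{x'}\tilde f(x',w),\,w\big)\Big).$$
Since $\nabla_w\tilde f=-\varphi$, the set $\Theta(\tilde{\mathcal D})$ is an isometric copy of $\Gamma(\tilde a,\tilde b)|\tilde{\mathcal D}$. It is $n$-rectifiable by Proposition 4.1.

**Proof of (1).** Let $(x,v)\in\Gamma(a,b)$ with $k(x)=k\ge1$. Choose the splitting so that $V(x)=\{(Mw,w):w\in\mathbb R^k\}$ for some matrix $M$. The projections of $\partial a(x)$ and $\partial b(x)$ to $\mathbb R^k$ then have interior points. Choose the data so that the first projection contains $\alpha$ and all $\alpha+se_l$, the second contains $\beta$, and $N>|(x',v'')|$.

If $(p',w)\in\partial a(x)$, then $a_w(x')=a(x)-w\cdot x''$ and
$$\partial a_w(x')=\{p:(p,w)\in\partial a(x)\}=\{p'\}.$$
The same holds for $b$. So all summands of $h$ are differentiable at $x'$, and
$$\varphi(x')=x'',\qquad\nabla\varphi_l(x')=-Me_l.$$
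Hence $(x',v'')\in\tilde{\mathcal D}$ and
$$\nabla_{x'}\tilde f(x',v'')=\nabla a_\alpha(x')-\nabla b_\beta(x')+M(v''-\alpha+\beta)=v'.$$
The last equality holds because $v$ and $(\nabla a_\alpha(x')-\nabla b_\beta(x'),\alpha-\beta)$ differ by an element of $V(x)$.

Thus $(x,v)=\Theta(x',v'')$. There are countably many choices of data, so (1) follows.

**Proof of (2).** The function $k(\cdot)$ is Borel, since each set $\{k(\cdot)\ge l\}$ is $\sigma$-compact. Let $Y_k$ be the part of $Y$ over $\{k(\cdot)=k\}$. The set $Y_0$ is empty. For $k\ge1$, fix data as above and put $A=\Theta^{-1}(Y_k)$.

The set $A$ is universally measurable. Its section at $x'$ lies in the projection to $\mathbb R^k$ of the fibre of $Y_k$ over $(x',\varphi(x'))$. So each section is Lebesgue-null.

Inside $B_N$, the function $\tilde c=\tilde a+\tilde b+\frac12|\cdot|^2$ is a convex function of $x'$ plus a positive multiple of $|w|^2$. There $\mu_{\tilde c}$ is the product of a Radon measure in $x'$ with Lebesgue measure in $w$. Fubini's theorem gives $\mu_{\tilde c}(A)=0$, and (3.4) gives $\mathcal H^n(\Theta(A))=0$. By the proof of (1), countably many such sets $\Theta(A)$ cover $Y$. ∎

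## 6. Proof of Theorem A

Say that a pair $(a,b)$ of finite convex functions *covers* $(x,t,v)$ if
$$t=a(x)-b(x)\quad\text{and}\quad v\in\partial a(x)-\partial b(x).$$
Let $D$ be a set-valued mapping that is empty where $f$ is infinite. Call $(f,D)$ *admissible* if countably many pairs suffice to cover all triples $(x,f(x),v)$ with $v\in D(x)$. By Theorem B, the graph of $D$ is then $n$-rectifiable.

**Lemma 6.1 (affine hulls).** *If $(f,D)$ is admissible, then so is $(f,\operatorname{aff}D)$. The countable family can be chosen so that, for each $x$, any finitely many triples $(x,f(x),v)$ with $v\in\operatorname{aff}D(x)$ are covered by a single pair.*

*Proof.* Suppose $(a_i,b_i)$ covers $(x,f(x),v_i)$ for $i=1,\dots,d$. Put
$$\hat a=\max_i\Big(a_i+\sum_{l\ne i}b_l\Big),\qquad\hat b=\sum_lb_l.$$
All terms in the maximum agree at $x$. Hence $\hat a(x)-\hat b(x)=f(x)$, and the convex set $P=\partial\hat a(x)-\partial\hat b(x)$ contains every $v_i$.

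Adding $N(\hat a+\hat b)$ to both functions preserves their difference and replaces $P$ by $P+N(P-P)$. For large integers $N$, this set contains any given finite subset of $\operatorname{aff}P$. Only countably many pairs arise in this way. ∎

**Lemma 6.2 (composition).** *Let $(g,D_g)$ and $(F_i,D_i)$, $1\le i\le m$, be admissible, with the $F_i$ finite. Then $(g\circ F,D)$ is admissible, where*
$$D(x)=\Big\{\sum_iy_iv_i:y\in D_g(F(x)),\ v_i\in D_i(x)\Big\}.$$

*Proof.* We use Hartman's construction [Ha]. Let $(a_i,b_i)$ cover $(x,F_i(x),v_i)$. Write $v_i=p_i-q_i$ with $p_i\in\partial a_i(x)$ and $q_i\in\partial b_i(x)$. Let $(\alpha,\beta)$ cover $(F(x),g(F(x)),y)$. Write $y=\xi-\eta$ with $\xi\in\partial\alpha(F(x))$ and $\eta\in\partial\beta(F(x))$.

By truncation, we may assume that $\alpha,\beta$ are $N$-Lipschitz for an integer $N$. The function $(s,t)\mapsto\alpha(s-t)+N\sum_i(s_i+t_i)$ is convex and nondecreasing in each variable. Therefore
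$$\hat a=\alpha(a_1-b_1,\dots,a_m-b_m)+N\sum_i(a_i+b_i)$$
is convex, and
$$\sum_i\big[(N+\xi_i)p_i+(N-\xi_i)q_i\big]\in\partial\hat a(x).$$
Define $\hat b$ in the same way from $\beta$. Subtracting the two subgradients shows that $(\hat a,\hat b)$ covers $(x,g(F(x)),\sum_iy_iv_i)$. Again only countably many pairs arise. ∎

**Lemma 6.3.** *For every $f\in\mathcal T$, the pair $(f,\partial_cf)$ is admissible.*

*Proof.* We check (T1), (T2) and (T3) in turn.

*DC and convex functions.* If $f=a-b$, then $\partial_cf\subset\partial a-\partial b$ by Clarke's sum rule [Cl, Section 2.3]. If $f$ is proper, lsc and convex, use the pairs $(f^N,0)$ given by its finite truncations.

*Definable functions.* Take a $C^2$ Whitney stratification of $\operatorname{epi}f$ [DM, 4.8]. A regular normal to $\operatorname{epi}f$ at a point of a stratum is normal to that stratum. By Whitney's condition (a), the same is true of limiting normals, and hence of Clarke normals. This is the argument of [DL, Proposition 3.2].

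Let $z_0$ be a point of a stratum $M$ whose normal space is not contained in $\mathbb R^n\times\{0\}$. Near $z_0$, write $M=\{\Phi_1=\dots=\Phi_k=0\}$, where the $\Phi_l$ are $C^2$ with independent gradients. After an invertible linear recombination, every $\Phi_l$ has nonzero derivative in the last variable at $z_0$. So each $\{\Phi_l=0\}$ is locally the graph of a function $h_l\in C^2(\mathbb R^n)$.

At points $(x,t)\in M$ near $z_0$, we have $t=h_l(x)$ for all $l$, and the vectors $(\nabla h_l(x),-1)$ span the normal space. Thus $(v,-1)$ is normal only if $v\in\operatorname{aff}\{\nabla h_l(x)\}_l$.

Countably many such neighbourhoods suffice. We obtain a countable family $\mathcal F$ of $C^2$ functions with
$$\partial_cf(x)\subset\operatorname{aff}\{\nabla h(x):h\in\mathcal F,\ h(x)=f(x)\}\quad\text{for all }x.$$
Since $C^2$ functions are DC, Lemma 6.1 applies.

*Compositions and sums.* For proper lsc $f$, the limiting normal cone to the epigraph consists of the positive multiples of $(v,-1)$ with $v\in\partial f(x)$, together with the vectors $(w,0)$ with $w\in\partial^\infty f(x)$ [RW, Theorem 8.9]. Hence
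$$\partial f(x)+\partial^\infty f(x)\subset\partial_cf(x)\subset\operatorname{aff}\partial f(x)+\operatorname{span}\partial^\infty f(x).\tag{6.1}$$
All three sets are empty if $\partial f(x)$ is empty.

Let $f=g\circ F$ be as in (T2), and assume the lemma for $g$ and the $F_i$. Let $D$ be the mapping of Lemma 6.2, formed from the Clarke subdifferentials. The chain rule [RW, Theorem 10.49] states that
$$\partial f(x)\subset\bigcup_{y\in\partial g(F(x))}\partial\langle y,F\rangle(x),\qquad\partial^\infty f(x)\subset\bigcup_{y'\in\partial^\infty g(F(x))}\partial\langle y',F\rangle(x).$$
Also $\partial\langle y,F\rangle(x)\subset\sum_iy_i\partial_cF_i(x)$. Thus $\partial f(x)\subset D(x)$.

Suppose $\partial f(x)\ne\emptyset$, and fix $y\in\partial g(F(x))$. Every $w\in\partial^\infty f(x)$ has the form
$$w=\sum_iy_i'v_i=\sum_i(y_i+y_i')v_i-\sum_iy_iv_i,$$
with $y'\in\partial^\infty g(F(x))$ and $v_i\in\partial_cF_i(x)$. By (6.1) for $g$, this is a difference of two elements of $D(x)$. By (6.1) for $f$, we get $\partial_cf(x)\subset\operatorname{aff}D(x)$. Lemmas 6.1 and 6.2 give admissibility.

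For $f=f_1+f_2$ as in (T3), put $D=\partial_cf_1+\partial_cf_2$. Adding covering pairs shows that $(f,D)$ is admissible. The sum rule [RW, Corollary 10.9] gives $\partial f\subset\partial f_1+\partial f_2$ and $\partial^\infty f\subset\partial^\infty f_1+\partial^\infty f_2$. As before, (6.1) gives $\partial_cf\subset\operatorname{aff}D$, and Lemma 6.1 applies. ∎

**Parts (1) and (4)** of Theorem A follow from Lemmas 6.2 and 6.3 and Theorem B(1).

**Part (2).** Suppose $f$ is proper, lsc near $x$, and $v\in\hat\partial f(x)$. After translating and subtracting an affine function, assume $x=v=0$ and $f(0)=0$. Given $\eta>0$, choose $0<\rho\le\eta$ so that $f$ is lsc and $f(z)\ge-\eta|z|$ on $B_\rho$. Put $\lambda=6\eta/\rho$.

For $|u|\le\eta$, the function $f(z)+\frac\lambda2|z|^2-u\cdot z$ vanishes at $0$ and is positive on the boundary of $B_\rho$. It therefore has an interior minimizer $z$ on $B_\rho$. Then $v'=u-\lambda z\in\hat\partial f(z)$ and $|v'|\le7\eta$.

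So the linear map $(z,v')\mapsto v'+\lambda z$ sends $\operatorname{gph}\hat\partial f\cap B_{8\eta}$ onto a set containing $B_\eta$. Hence every neighbourhood of $(x,v)$ meets $\operatorname{gph}\hat\partial f$ in a set of positive $\mathcal H^n$ measure.

Every member of $\mathcal T$ is lsc or definable. If $f$ is proper and lsc, then $\operatorname{gph}\hat\partial f$ is nonempty [RW, Corollary 8.10], and it is dense in $\operatorname{gph}\partial f$ by definition.

If $f$ is proper and definable, stratify its domain so that $f$ is $C^1$ on each stratum. Near a point of a stratum of maximal dimension, $f$ is a $C^1$ function plus the indicator of a manifold, as in [DL, Theorem 3.7]. So $f$ is lsc there and has a regular subgradient. This proves (2).

**Part (3).** Let $Y$ be the set in question. We first check measurability.

The graph of $\partial_cf$ is Borel. For definable $f$, it is definable. For lsc $f$, the graph of $\operatorname{conv}N_{\operatorname{epi}f}$ is $\sigma$-compact by Carathéodory's theorem. Its fibrewise closure is then Borel, as one sees by testing against rational balls.

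A point $v$ of a convex set $S$ lies outside $\operatorname{ri}S$ exactly when some $v'\in S$ satisfies $v+(v-v')/l\notin S$ for all positive integers $l$. So $Y$ is analytic. The sets $\{x:\dim\partial_cf(x)\ge l\}$ are analytic too. For every pair $(a,b)$, the set
$$Y_{a,b}=\{(x,v)\in Y\cap\Gamma(a,b):\dim\partial_cf(x)\le\dim(\partial a(x)-\partial b(x))\}$$
is therefore universally measurable.

The relative boundary of a $d$-dimensional convex set is $\mathcal H^k$-null for every $k\ge d$. So Theorem B(2) gives $\mathcal H^n(Y_{a,b})=0$.

Finally, let $(x,v)\in Y$. By Lemmas 6.1 and 6.3, one pair from a fixed countable family covers both $v$ and an affine basis of $\partial_cf(x)$. Thus countably many sets $Y_{a,b}$ cover $Y$. ∎

## 7. Proofs of the corollaries

**Corollary C.** The Clarke critical points of $f-\langle v,\cdot\rangle$ are the points $x$ with $(x,v)\in\operatorname{gph}\partial_cf$. Cover this graph by an $\mathcal H^n$-null set and countably many $n$-dimensional $C^1$ manifolds.

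Under the projection $(x,v)\mapsto v$, this null set and the set in Theorem A(3) have Lebesgue-null images. By the area formula, so do the critical points of the projection restricted to each manifold. The remaining part of each manifold is covered by countably many graphs $\{(\xi_j(v),v)\}$ of $C^1$ local inverses. ∎

**Corollary D(1).** For $\eta>0$, put
$$N_\eta=\{(x,u):|x|\le1/\eta,\ f(x)=0,\ |u|=1,\ \eta u\in\partial_cf(x)\}.$$
A zero $x$ of $f$ is a minimizer, so the convex set $\partial_cf(x)$ contains $0$. Hence the sets $N_{1/l}$, $l\in\mathbb N$, cover the set in question. For the same reason, the compact set
$$\{(x,tu):(x,u)\in N_\eta,\ \eta/2\le t\le\eta\}$$
lies in $\operatorname{gph}\partial_cf$. It is $d$-rectifiable by Theorem B, and has finite $\mathcal H^d$ measure by (3.4).

By the slicing theorem [Fe, 3.2.22], almost every level set of the Lipschitz function $(x,v)\mapsto|v|$ on it is $(d-1)$-rectifiable. Each level $t\in[\eta/2,\eta]$ is a bi-Lipschitz copy of $N_\eta$. ∎

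**Corollary D(2).** The reduction to parallel slices follows [ELR] and [PZ]. Consider a pair $(\sigma,u)$ and a corresponding segment. Some coordinate, say the last, is nonconstant on the segment. So the segment contains points $(p,s)$ and $(q,t)$ with rational $s<t$. Let $K_s,K_t\subset\mathbb R^{d-1}$ be the slices of $K$ at these heights.

Since $u\perp\sigma$, the first $d-1$ coordinates of $u$ are not all zero. After permuting and reflecting those coordinates, $u$ is a positive multiple of $(x,1,\tau)$ with $x\in\mathbb R^{d-2}$. Define convex functions on $\mathbb R^{d-2}$ by
$$a(z)=\max_{y\in K_t}(z,1)\cdot y,\qquad b(z)=\max_{y\in K_s}(z,1)\cdot y,$$
and put $f=a-b$.

At $z=x$ the maxima are attained at $q$ and $p$. So the vector $v$ formed by the first $d-2$ coordinates of $q-p$ satisfies $(x,v)\in\Gamma(a,b)$. Moreover, $\pm\sigma$ and $u$ are the normalizations of
$$\big(v,\ f(x)-x\cdot v,\ t-s\big)\qquad\text{and}\qquad\big(x,\ 1,\ -f(x)/(t-s)\big).$$
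Thus the pairs $(\sigma,u)$ are covered by countably many locally Lipschitz images of sets $\Gamma(a,b)$ with $n=d-2$. Theorem B completes the proof. ∎
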